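\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\noindent{\it #1.}}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{\textbf{Soliton resolution for the short-pulse equation\\ beyond wave breaking}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the long-time behavior of the short-pulse equation for arbitrary data in its energy space, including data that break and form shocks. Every entropy solution resolves, uniformly in space, into decoupled reflectionless waves, each having a single speed. Along a set of times of density one, these waves are modulated pulses or bound states of such pulses. No smallness, weighted decay, or spectral assumption is made. The proof relies on a form of the Lax pair whose curvature is bounded by the entropy dissipation.
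\end{abstract}

\section{Introduction}

Few-cycle light pulses in a cubic medium are modeled by the short-pulse equation of Sch\"afer \& Wayne \cite{SW},
\begin{equation}\label{sp}
u_{xt}=u+\tfrac16(u^3)_{xx},\qquad u(x,0)=u_0(x).
\end{equation}
Sakovich \& Sakovich \cite{SS05,SS06} showed that this equation is integrable and found its modulated pulses. For a smooth solution, the tangent angle $w$ of the graph, as a function of the arclength $y$, solves the sine--Gordon equation $w_{yt}=\sin w$. The pulse with eigenvalue $\lambda=\xi+i\eta$, $\xi,\eta>0$, corresponds to the breather
\begin{equation}\label{pulse}
w=-4\arctan\frac{\eta\sin\big(2\xi(y-ct)+\psi\big)}{\xi\cosh 2\eta(y+ct)},\qquad c=\frac1{4|\lambda|^2}.
\end{equation}
It travels to the left with speed $c$, and it is single-valued for all $t$ exactly when $\arg\lambda\le\pi/8$. We write $Q_{\lambda,\psi}(x)$ for its profile at $t=0$. Pulses with several eigenvalues were constructed by Matsuno \cite{Ma}.

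Pelinovsky \& Sakovich \cite{PS} proved global well-posedness of (\ref{sp}) for small data in $H^2$. Their motivation was the long-time dynamics near the pulses. Large data may break in finite time \cite{LPS}. After breaking, the sine--Gordon flow produces multi-valued curves. A single-valued continuation is the entropy solution, which has shocks and is irreversible. Coclite \& di Ruvo \cite{CR} proved well-posedness of bounded entropy solutions under zero-mean and decay conditions, with bounds that grow in time.

The known long-time results concern the flow without shocks. Okamoto \cite{Ok} proved modified scattering for small localized data. Boutet de Monvel, Shepelsky, \& Zielinski \cite{BSZ}, Xu \cite{Xu}, and Yang \& Fan \cite{YF} obtained asymptotics from a Riemann--Hilbert problem. The last paper gives soliton resolution for weighted data with finitely many simple eigenvalues and no spectral singularities; see \cite{CLL} for the sine--Gordon equation. These methods need the explicit evolution of the scattering data, which shocks destroy. In this paper, we prove soliton resolution for entropy solutions.

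We use two conserved quantities of smooth solutions, denoted by $H_{-1}$ and $H_0$ in \cite{PS}:
\[
M(u)=\int_\R u^2dx,\qquad \ell(u)=\int_\R\Big(\sqrt{1+u_x^2}-1\Big)dx .
\]
For $u\in BV_\loc$, the total mass of the singular part of $u_x$ is added to $\ell$, so that $\ell$ is the excess length of the graph. The energy space is
\[
X=\{u\in L^2(\R):\ \ell(u)<\infty\}.
\]
It contains $H^1$ and $L^2\cap BV$. A subset of $X$ is called bounded if $M$ and $\ell$ are bounded on it. An {\em entropy solution} is a distributional solution $u\in C([0,\infty),L^1_\loc)$ of (\ref{sp}), bounded in $X$ on bounded time intervals, such that
\begin{equation}\label{entropy}
E(u)_t-F(u)_x\le E'(u)v,\qquad v:=u_t-\tfrac16(u^3)_x,
\end{equation}
for all convex $E\in C^2$, where $F'=\frac12u^2E'$. We show in Section 2 that $v\in L^2_\loc$ and that every $u_0\in X$ has a unique global entropy solution.

To each $u\in X$ we attach in Section 3 the Wronskian $a(\lambda)$ of the Jost solutions of $\Psi_x=i\lambda(\sigma_3+u_x\sigma_1)\Psi$, where $\sigma_j$ are the Pauli matrices. It is analytic in the upper half-plane $\C_+$. A nonzero $q\in X$ is called a {\em pulse state} of speed $c=1/(4\rho^2)$ if
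\begin{equation}\label{state}
e^{i\lambda\ell(q)}a(\lambda)=\exp\Big(\frac{2i\kappa\lambda}{\rho^2-\lambda^2}\Big)\prod_j\frac{(\lambda-\lambda_j)(\lambda+\bar\lambda_j)}{(\lambda-\bar\lambda_j)(\lambda+\lambda_j)},\qquad |\lambda_j|=\rho,
\end{equation}
where $\kappa\ge0$ and the eigenvalues $\lambda_j$ lie in the open first quadrant. Thus $q$ is reflectionless and all its spectrum has one speed. If $\kappa=0$, we call $q$ a {\em multi-pulse}. We shall see that a multi-pulse with $N<\infty$ eigenvalues is a classical $N$-pulse, and that one with infinitely many is a uniform limit of $N$-pulse curves. The states with $\kappa>0$ are analogues of the rogue waves of infinite order \cite{BLM}.

\begin{theorem}\label{main}
Let $u$ be the entropy solution with data $u_0\in X$. As $t\to\infty$, the function $a(\lambda,t)$ converges locally uniformly in $\C_+$ to a limit $a_\infty\not\equiv0$. Let $\Lambda$ be the list of zeros of $a_\infty$ in the open first quadrant, repeated according to multiplicity.

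{\rm(i)} Every sequence $t_n\to\infty$ has a subsequence for which there are at most countably many pulse states $q_k$, with speeds $c_k$, and points $x_n^k$ such that $\sum_k\|q_k\|_{L^\infty}\le\frac12\ell(u_0)$ and
\begin{equation}\label{resolution}
\lim_{n\to\infty}\Big\|u(\cdot,t_n)-\sum_kq_k(\cdot-x_n^k)\Big\|_{L^\infty(\R)}=0.
\end{equation}
Moreover, $x_n^k/t_n\to-c_k$, $|x_n^k-x_n^j|\to\infty$ for $j\ne k$, and the eigenvalues of all the $q_k$ together form exactly the list $\Lambda$.

{\rm(ii)} There is a set $\mathcal T\subset[0,\infty)$ of density one such that all the $q_k$ are multi-pulses whenever $t_n\in\mathcal T$. If the singular inner factor of $a_\infty$ has no point masses on $\R$, then one can take $\mathcal T=[0,\infty)$.
\end{theorem}

Here density one means $|\mathcal T\cap[0,T]|/T\to1$ as $T\to\infty$. When no two eigenvalues have the same speed, the theorem takes the familiar form.

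\begin{corollary}\label{cor}
For every $u_0\in X$, the size of the largest jump of $u(\cdot,t)$ tends to zero as $t\to\infty$. If the entries $\lambda_j$ of $\Lambda$ have distinct moduli, then $\arg\lambda_j\le\pi/8$, and there are functions $\psi_j(t)$ and $x_j(t)$ such that, as $t\to\infty$ in $\mathcal T$,
\[
\Big\|u(\cdot,t)-\sum_jQ_{\lambda_j,\psi_j(t)}\big(\cdot-x_j(t)\big)\Big\|_{L^\infty(\R)}\to0,\qquad \frac{x_j(t)}t\to-\frac1{4|\lambda_j|^2}.
\]
\end{corollary}

The list $\Lambda$ may be empty, finite, or infinite. For global $H^2$ solutions, $a_\infty=a(\cdot,0)$. In general, shocks move the eigenvalues, and the corollary says that the surviving pulses lie at or below the breaking threshold. We do not know whether states with $\kappa>0$ can really appear at the exceptional times, and we obtain no decay rate for the remainder.

The idea of identifying limits of translates as reflectionless comes from Remling's theorem \cite{Re}; see Kotani \cite{Ko} for the KdV flow. For the Benjamin--Ono equation, soliton resolution was proved by Gassot, G\'erard, \& Miller \cite{GGM}, and convergence on traveling windows for $L^2$ data by Badreddine, Killip, \& Vi\c san \cite{BKV}. Both papers use an explicit solution formula. Our argument instead writes the Lax pair so that its entries are entropies and entropy fluxes. The Jost solutions then obey their time evolution up to an integrable error, and a maximum principle in $\lambda$ takes the place of the steepest descent method.

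Section 2 treats well-posedness in $X$. Section 3 studies the spectral problem and the pulse states. Long-time limits of translates are identified in Section 4. The two parts of Theorem \ref{main} are proved in Sections 5 and 6.

\section{Global well-posedness of the short-pulse equation (\ref{sp}) in energy space}

The functional $\ell$ is lower semicontinuous under $L^1_\loc$ convergence on any open interval, and mollification does not increase it. If a unit interval contributes $\ell_I$ to $\ell$, the variation of $u$ on it is at most $\ell_I+\sqrt{2\ell_I}$. Hence
\begin{equation}\label{amalgam}
\sum_{j\in\mathbb Z}\|u\|^2_{L^\infty(j,j+1)}\le C\big(M+\ell+\ell^2\big).
\end{equation}
Thus elements of $X$ vanish at infinity, and bounded subsets of $X$ are bounded in $L^\infty$ and precompact in $L^1_\loc$. Let $e^{tL}$ be the unitary group with symbol $e^{-it/k}$, so that $L=\partial_x^{-1}$.

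\begin{lemma}\label{lem-v}
Let $u\in C([0,\infty),L^1_\loc)$ be a distributional solution of (\ref{sp}), bounded in $X$ on bounded time intervals. Then $v_x=u$ and
\begin{equation}\label{duhamel}
v=\partial_te^{tL}u_0+\frac16\int_0^te^{(t-s)L}u^3(s)\,ds.
\end{equation}
The map $x\mapsto v(x,\cdot)\in L^2(0,T)$ is continuous and tends to zero as $|x|\to\infty$.
\end{lemma}

\begin{proof}
The Fourier transform of (\ref{sp}) on $k\neq0$ gives $u=e^{tL}u_0+\frac16\int_0^te^{(t-s)L}(u^3)_xds$, and (\ref{duhamel}) follows. By Plancherel's theorem in the variable $1/k$, the first term of (\ref{duhamel}) has norm $\|u_0\|_{L^2}$ in $L^2(\R_t)$ for each $x$. Approximating $\hat u_0$ by functions in $C_c^\infty(\R\setminus\{0\})$ proves the last assertion for this term. The second term is bounded in $H^1$ on $[0,T]$, since its $x$-derivative is $u-e^{tL}u_0$. Dominated convergence proves the assertion for it.
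\end{proof}

For an entropy solution, (\ref{entropy}) with $E=u^2/2$ defines the {\em dissipation measure}
\[
\mu:=\big(\tfrac12v^2+\tfrac18u^4\big)_x-\big(\tfrac12u^2\big)_t\ \ge0.
\]
Put $m(I)=\mu(\R\times I)$. The measure $m$ has no atoms because $u\in C([0,\infty),L^2_\loc)$. Integrating over lines and half-lines and using Lemma \ref{lem-v}, we find
\begin{equation}\label{mass}
M(u(t_1))-M(u(t_2))=2m([t_1,t_2]),\qquad \sup_x\int_0^\infty v(x,t)^2dt\le M(u_0).
\end{equation}
In particular, $m$ is finite and $u\in C([0,\infty),L^2)$. For any real $E\in C^2$, applying (\ref{entropy}) to $\frac12\sup|E''|\,u^2\pm E$ gives
\begin{equation}\label{production}
|E(u)_t-F(u)_x-E'(u)v|\le\sup|E''|\,\mu,
\end{equation}
where the supremum is taken over $|u|\le\|u\|_{L^\infty}$.

\begin{theorem}\label{gwp}
Every $u_0\in X$ has a unique entropy solution. The functions $M(u(t))$ and $\ell(u(t))$ are nonincreasing.
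\end{theorem}

\begin{proof}
Mollify $u_0$ and solve $u_t=Lu+\frac16(u^3)_x+\varepsilon u_{xx}$ by Duhamel's formula in $H^j$, $j\ge3$. The solution persists as long as it stays bounded. We have $\frac d{dt}M=-2\varepsilon\|u_x\|_{L^2}^2$. With $n(p)=\sqrt{1+p^2}$,
\[
n(u_x)_t=\big(\tfrac12u^2n(u_x)\big)_x+\varepsilon n'(u_x)u_{xxx},
\]
so $\frac d{dt}\ell=-\varepsilon\int n''(u_x)u_{xx}^2dx\le0$. By (\ref{amalgam}), the solution is global and bounded uniformly in $\varepsilon$. The function $u_t-\frac16(u^3)_x-\varepsilon u_{xx}$ is given by (\ref{duhamel}) with $u^3+6\varepsilon u_x$ in place of $u^3$, so it is bounded in $L^2_\loc$. Hence a subsequence converges in $C([0,T],L^1_\loc)$ for every $T$. The limit satisfies (\ref{sp}), (\ref{entropy}), and $\ell(u(t))\le\ell(u_0)$.

Let $u,\tilde u$ be entropy solutions with the same data, and put $\|f\|_*=\sup_j\|f\|_{L^1(j,j+1)}$. Kruzhkov's doubling of variables \cite{Kr} gives
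\[
|u-\tilde u|_t-\tfrac16|u^3-\tilde u^3|_x\le|v-\tilde v|,
\]
so that $\|(u-\tilde u)(t)\|_*\le C\int_0^t\|v-\tilde v\|_*ds$ on $[0,T]$. By (\ref{amalgam}), $\|u^3-\tilde u^3\|_{L^1}\le C\|u-\tilde u\|_*$. The operator $e^{tL}-I$ is a convolution on a half-line with the kernel $\sqrt{t/x}\,J_0'(2\sqrt{tx})$, which is bounded by $Ct$ \cite[Section 2]{PS}. Therefore (\ref{duhamel}) gives $\|(v-\tilde v)(t)\|_*\le C\int_0^t\|u-\tilde u\|_*ds$, and $u=\tilde u$ by Gronwall's inequality. Uniqueness from any initial time shows that $\ell$ is nonincreasing.
\end{proof}

\begin{remark}\label{rem-limit}
{\rm The translates $u(x_n+\cdot,t_n+\cdot)$ with $t_n\to\infty$ are bounded in $X$. By (\ref{mass}) and the equation, they are equicontinuous in time with values in $L^1_\loc$. A subsequence therefore converges in $C(\R,L^1_\loc)$ to an entropy solution $q$ defined for all $t\in\R$. We call $q$ a {\em limit solution}. Its dissipation measure vanishes, because $m$ is finite. By (\ref{production}), $q(-x,-t)$ is an entropy solution too, and so $M(q(t))$ and $\ell(q(t))$ are constant.}
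\end{remark}

\section{Correspondence between pulses and spectral data}

The substitution $\Psi=e^{i\lambda u\sigma_1}\Phi$ removes $u_x$ from the spectral problem and gives
\begin{equation}\label{spectral}
\Phi_x=U\Phi,\qquad U=i\lambda S,\qquad S=\sigma_3\cos2\lambda u-\sigma_2\sin2\lambda u.
\end{equation}
Let $Y(x,x')$ be its transfer matrix from $x'$ to $x$. We write $\eta=\im\lambda$, and $K$ denotes an upper bound for $\ell(u)+2\|u\|_{L^\infty}$ over all functions $u$ under consideration. Standard facts on bounded analytic functions can be found in \cite{Ga}.

\begin{lemma}\label{lem-jost}
Let $u\in X$ and $\lambda\in\C_+$.

{\rm(a)} Equation (\ref{spectral}) has unique solutions $e^{\pm i\lambda x}\phi_\pm$ with $\phi_+(+\infty)=e_1$ and $\phi_-(-\infty)=e_2$. They are analytic in $\lambda$ and continuous in $u\in L^2$ on bounded subsets of $X$. Every solution that is $O(e^{\mp\eta x})$ as $x\to\pm\infty$ is a multiple of $e^{\pm i\lambda x}\phi_\pm$.

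{\rm(b)} We have $|\phi_\pm|\le e^{K\eta}$ and $\|Y(x,x')\|\le e^{(|x-x'|+K)\eta}$. With $a:=\det(\phi_+,\phi_-)$, we have $\phi_+(-\infty)=ae_1$ and $\phi_-(+\infty)=ae_2$. The function $A:=e^{i\lambda\ell(u)}a$ satisfies $|A|\le1$ and $A(-\bar\lambda)=\overline{A(\lambda)}$.

{\rm(c)} We have $a(i\eta)\ge1$, and $\log A(i\eta)=o(\eta)$ as $\eta\to\infty$.
\end{lemma}

\begin{proof}
(a) The components of $\phi_+=(\alpha,\beta)^T$ solve
\begin{equation}\label{ab}
\begin{aligned}
\alpha'&=i\lambda(\cos2\lambda u-1)\alpha-\lambda\beta\sin2\lambda u,\\
\beta'+2i\lambda\beta&=\lambda\alpha\sin2\lambda u+i\lambda(1-\cos2\lambda u)\beta.
\end{aligned}
\end{equation}
Integrate both equations from $+\infty$. The kernel $e^{2i\lambda x}$ belongs to $L^1\cap L^2(\R_+)$. We thus obtain a contraction for $(\alpha,\beta)$ in $L^\infty\times(L^2\cap L^\infty)$ on $(R,\infty)$ once $\|u\|_{L^2(R,\infty)}$ is small, locally uniformly in $\lambda$. The construction of $\phi_-$ is symmetric. Two solutions decaying at the same end have zero Wronskian.

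(b) Complete the graph of $u$ by vertical segments at the jumps. Parametrize it by arclength as $(x(y),\tilde u(y))$, with $x'=\cos w\ge0$, $\tilde u'=\sin w$, and $y-x(y)\to0$ as $y\to-\infty$. Put $\ell_-=y-x(y)$, $\ell_+=\ell(u)-\ell_-$, and
\[
\psi_\pm(y)=e^{i\lambda\ell_\pm(y)}e^{i\lambda\tilde u(y)\sigma_1}\phi_\pm(x(y)).
\]
Since $\tilde u=u(x(y))$ almost everywhere on $\{x'\ne0\}$, the chain rule gives
\begin{equation}\label{arc}
\psi_\pm'=i\lambda(\Sigma\mp1)\psi_\pm,\qquad\Sigma=\sigma_3\cos w+\sigma_1\sin w.
\end{equation}
The matrix $\Sigma$ is Hermitian with eigenvalues $\pm1$. Hence $|\psi_+|$ is nondecreasing, $|\psi_-|$ is nonincreasing, and $|\psi_\pm|\le1$. This bounds $\phi_\pm$ and $A=\det(\psi_+,\psi_-)$. The same substitution bounds $Y$. The integrated second equation in (\ref{ab}) gives $\beta(-\infty)=0$, and then $\alpha(-\infty)=a$. The limit of $\phi_-$ is found in the same way. The symmetry follows from $U(-\bar\lambda)=\overline{U(\lambda)}$.

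(c) By comparison with constants, the equation $h'=\sinh2\eta(h-u)$ has a bounded solution on $\R$ with $h(\pm\infty)=0$. Direct substitution shows that
\[
\exp\Big(-\eta\int_0^x\sqrt{1+h'^2}\,dx'\Big)\,(\cosh\eta h,\ \sinh\eta h)^T
\]
solves (\ref{spectral}) for $\lambda=i\eta$. It is a multiple of $e^{-\eta x}\phi_+$ by (a), so $a(i\eta)=e^{\eta\ell(h)}\ge1$. By (b), $\ell(h)\le\ell(u)$. Since $|h-u|\le|h'|/(2\eta)$, we have $h\to u$ in $L^1_\loc$ as $\eta\to\infty$. Lower semicontinuity gives $\ell(h)\to\ell(u)$.
\end{proof}

Part (c) recovers the length of a curve from its development at imaginary $\lambda$, in the spirit of Hambly \& Lyons \cite{HL}. Below, square brackets indicate the potential.

\begin{lemma}\label{lem-limit}
Let $u_n$ be bounded in $X$ and $u_n\to q$ in $L^1_\loc$. Along a subsequence, locally uniformly in $(x,\lambda)\in\R\times\C_+$,
\[
\phi_\pm[u_n]\to\gamma_\pm\phi_\pm[q],\qquad a[u_n]\to\gamma_+\gamma_-a[q],
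\]
where $\gamma_\pm(\lambda)$ are analytic and $|\gamma_\pm|\le e^{K\eta}$.
\end{lemma}

\begin{proof}
The theorems of Montel and Arzel\`a--Ascoli give limits $\chi_\pm$ with $|\chi_\pm|\le e^{K\eta}$. The functions $e^{\pm i\lambda x}\chi_\pm$ solve (\ref{spectral}) for $q$. Apply Lemma \ref{lem-jost}(a), and let $x\to\pm\infty$ to bound $\gamma_\pm$.
\end{proof}

We recall how $N$-pulses are obtained by dressing. Let $\Theta(y,\lambda)$ be a $2\times2$ matrix that is rational and inner in $\lambda$, with $\Theta(y,0)=I$ and $\Theta(y,-\bar\lambda)=\overline{\Theta(y,\lambda)}$. Suppose that $\det\Theta$ is a fixed product of $N$ of the Blaschke factors in (\ref{state}), and that
\begin{equation}\label{dressing}
\Theta(y,\lambda)e^{i\lambda y\sigma_3}\Theta(0,\lambda)^{-1}\quad\text{is entire in }\lambda.
\end{equation}
By Liouville's theorem, $\Theta$ is determined by $\Theta(0,\cdot)$. The associated $N$-pulse curve is
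\begin{equation}\label{sym}
x=y+i\partial_\lambda\Theta_{22}(y,0),\qquad u=-i\partial_\lambda\Theta_{21}(y,0).
\end{equation}
For simple eigenvalues, (\ref{dressing}) says that $\Theta(y,\lambda_j)$ annihilates $(b_je^{2i\lambda_jy},1)^T$ with constant $b_j\ne0$. This is the reflectionless Riemann--Hilbert problem of \cite{BSZ}, and it produces the multi-breathers of \cite{Ma}. For $N=1$ and $b_1(t)=b_1(0)e^{-it/(2\lambda_1)}$, it produces a translate of the pulse (\ref{pulse}).

\begin{lemma}\label{lem-state}
Let $q\in X$ satisfy (\ref{state}). Then $q$ is continuous, its graph is a real-analytic curve, and
\begin{equation}\label{trace}
2\|q\|_{L^\infty}\le\ell(q)=\rho^{-2}\Big(2\kappa+4\sum_j\im\lambda_j\Big).
\end{equation}
In particular, $A\equiv1$ implies $q=0$. The graph of a multi-pulse is an $N$-pulse curve if it has $N<\infty$ eigenvalues, and is a uniform limit of such curves otherwise.
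\end{lemma}

\begin{proof}
Put $\Theta=(\psi_+,\psi_-)$. Its columns have norm at most one, and $|\det\Theta|=|A|=1$ almost everywhere on $\R$. Hence its boundary values are unitary, $\|\Theta\|\le1$, and $\|\Theta^{-1}\|\le1/|A|$ in $\C_+$. The reflection $\Theta(\lambda)=(\Theta(\bar\lambda)^*)^{-1}$ continues $\Theta$ analytically to $\{|\lambda|<\rho\}$ and to $\{|\lambda|>\rho\}\cup\{\infty\}$, with local bounds independent of $y$. By (\ref{arc}),
\begin{equation}\label{theta}
\Theta_y=i\lambda(\Sigma\Theta-\Theta\sigma_3).
\end{equation}
Integrate in $y$ and let $\lambda\to\infty$. This gives $\Sigma=\Theta(y,\infty)\sigma_3\Theta(y,\infty)^{-1}$ for almost every $y$. With this substitution, (\ref{theta}) is an autonomous analytic differential equation in the Banach space of bounded analytic matrix functions on $\{|\lambda|>2\rho\}$. Thus $\Sigma$ is real-analytic in $y$. Since $x'(y)=\cos w\ge0$ is analytic and not identically zero, there are no vertical segments, and $q$ is continuous.

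By Vitali's theorem, the limits $\psi_+(+\infty)=e_1$ and $\psi_-(-\infty)=e_2$ hold uniformly near $\lambda=0$. Expanding (\ref{theta}) at $\lambda=0$, we obtain
\[
\Theta(y,0)=I,\qquad-i\partial_\lambda\Theta(y,0)=\begin{pmatrix}\ell_+&\tilde u\\ \tilde u&\ell_-\end{pmatrix}.
\]
This proves (\ref{sym}). The last matrix is nonnegative because $\|\Theta(y,i\eta)\|\le1$, and its trace is $-iA'(0)$. This proves (\ref{trace}).

Property (\ref{dressing}) follows from (\ref{theta}). If $A$ is a finite Blaschke product, then $\Theta$ is rational and we have an $N$-pulse curve. If it is infinite, let $B_N$ collect finitely many eigenvalues with their full multiplicities. Factor $\Theta=\tilde\Theta\Theta_N$ into inner matrices equal to $I$ at $\lambda=0$, with $\det\Theta_N=B_N$ \cite{Po}. The factorization is unique, so it respects the symmetry. Since $\tilde\Theta$ is invertible at the zeros of $B_N$, the factor $\Theta_N$ inherits (\ref{dressing}). Finally, $-i\partial_\lambda\tilde\Theta(y,0)$ is nonnegative and its trace is a tail of the series in (\ref{trace}). So the curves (\ref{sym}) of $\Theta_N$ converge to that of $\Theta$ uniformly in $y$.
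\end{proof}

\section{Long-time limits of entropy solutions}

Let $u$ be an entropy solution. With $S^\perp=\sigma_2\cos2\lambda u+\sigma_3\sin2\lambda u$, put
\[
V=F(u)-i\lambda v\sigma_1,\qquad F(u)=i\Big(\frac{\lambda u^2}2-\frac1{4\lambda}\Big)S-\frac{iu}2S^\perp .
\]
Both $U$ and $V$ are trace-free, and they are skew-Hermitian for real $\lambda\neq0$. Primes denote derivatives in $u$. From $S'=-2\lambda S^\perp$, $(S^\perp)'=2\lambda S$, $[S,S^\perp]=-2i\sigma_1$, and $[S,\sigma_1]=2iS^\perp$, we get
\[
F'=\tfrac12u^2U',\qquad[U,F]=-i\lambda u\sigma_1,\qquad[U,-i\lambda\sigma_1]=-U'.
\]
So $F$ is the flux of the matrix entropy $U$. Since $v_x=u$,
\begin{equation}\label{curvature}
U_t-V_x+[U,V]=U(u)_t-F(u)_x-U'(u)v.
\end{equation}
By (\ref{production}), the curvature (\ref{curvature}) is a measure bounded by $C|\lambda|^3e^{K\eta}\mu$. In what follows, $C(\lambda)$ denotes a function that is bounded on bounded subsets of $\C_+$, and $\theta=\lambda x-t/(4\lambda)$.

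\begin{lemma}\label{lem-lax}
Fix $s\in\R$. For almost every $z$ and all $\lambda\in\C_+$, the continuous functions $t\mapsto\phi_\pm(z+st,t)$ have locally bounded variation and satisfy
\begin{equation}\label{ray}
d\phi_\pm=(W\mp i\dot\theta)\phi_\pm\,dt+dR_\pm,\qquad|dR_\pm|\le C(\lambda)\,dm,
\end{equation}
where $W=V+sU$ and $\dot\theta=s\lambda-1/(4\lambda)$. The bound is independent of $s$ and $z$.
\end{lemma}

\begin{proof}
For smooth $U$ and $V$, differentiation in $x$ verifies the identity
\begin{multline*}
\partial_tY(x,x')-V(x)Y(x,x')+Y(x,x')V(x')\\
=\int_{x'}^xY(x,z)\big(U_t-V_x+[U,V]\big)(z)Y(z,x')\,dz.
\end{multline*}
Apply it to mollifications of $U$ and $V$ in $(x,t)$. Their transfer matrices converge locally uniformly, because $u\in C([0,\infty),L^1_\loc)$. Their curvature is the mollification of (\ref{curvature}) plus a term tending to zero in $L^1_\loc$. Multiply by $e^{i\lambda(x'-x)}$, with $x<x'$, and pass to the limit. By Lemma \ref{lem-jost}(b), the resulting left side is a measure bounded by $C(\lambda)\,dm\,dx\,dx'$.

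Apply this matrix to $e_1$, average over $x'\in(R,R+1)$, and let $R\to\infty$. Then $e^{i\lambda(x'-x)}Y(x,x')e_1\to\phi_+(x,t)$ boundedly. By Lemma \ref{lem-v}, $V(x',\cdot)\to-i\sigma_3/(4\lambda)$ in $L^1(0,T)$. The same argument applies at $-\infty$, and we obtain
\[
\Big|\partial_t\phi_\pm-\Big(V\pm\frac i{4\lambda}\Big)\phi_\pm\Big|\le C(\lambda)\,dm\,dx,\qquad\partial_x\phi_\pm=(U\mp i\lambda)\phi_\pm .
\]
Change variables to $(z,t)=(x-st,t)$, integrate over a time interval, and average over a shrinking interval of $z$. The functions $\phi_\pm$ are continuous, and $v$ is Lipschitz in $x$. We therefore get (\ref{ray}) at every $z$ that is a Lebesgue point of the maps $z\mapsto u(z+s\,\cdot,\cdot)\in L^1(0,T)$, $T\in\mathbb N$.
\end{proof}

Since $W$ is trace-free, (\ref{ray}) gives
\begin{equation}\label{a-conv}
|a(\lambda,t_2)-a(\lambda,t_1)|\le C(\lambda)\,m([t_1,t_2]).
\end{equation}
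Hence $a(\cdot,t)\to a_\infty$ uniformly on bounded subsets of $\C_+$. By Lemma \ref{lem-jost}, $|a_\infty|\le e^{K\eta}$ and $a_\infty(i\eta)\ge1$.

The next lemma is the main step. It expresses that the spectrum faster than a given ray ends up on its left, and the slower spectrum on its right.

\begin{lemma}\label{lem-key}
Let $t_n\to\infty$ and $-x_n/t_n\to c\in[-\infty,\infty]$. Put $\rho=(4c)^{-1/2}$, with $\rho=\infty$ if $c\le0$. For each compact $J\subset(0,\infty)\setminus\{\rho\}$ there is $C_J$, depending only on $u$, $\rho$, and $J$, such that for $\lambda\in\C_+$ with $|\lambda|\in J$,
\begin{align*}
\liminf_{n\to\infty}|\phi_+(x_n,t_n,\lambda)|&\ge e^{-C_J\eta}\quad\text{if }|\lambda|<\rho,\\
\liminf_{n\to\infty}|\phi_-(x_n,t_n,\lambda)|&\ge e^{-C_J\eta}\quad\text{if }|\lambda|>\rho.
\end{align*}
\end{lemma}

\begin{proof}
The function $a_\infty$ has nonzero nontangential limits almost everywhere on $\R$. So we can choose $0<\rho_1<\rho_2<\rho$, with $J\cap(0,\rho)\subset(\rho_1,\rho_2)$, such that $|a_\infty|\ge2\delta>0$ on the two arcs of the half-annulus
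\[
D=\{\lambda\in\C_+:\rho_1<|\lambda|<\rho_2\}.
\]
By (\ref{a-conv}), $|a(\cdot,t)|\ge\delta$ on these arcs for all $t\ge t_0$, if $t_0$ is large. Fix $\lambda_*\in D$ and $\varepsilon>0$. Choose $x_0$ so large that $|\alpha(x,t_0,\lambda_*)-1|\le\varepsilon$ for $|x-x_0|\le1$.

Join $(x_0,t_0)$ to $(x_n,t_n)$ by a segment, and shift it horizontally by less than $1/n$ so that Lemma \ref{lem-lax} applies. The shift is harmless because $\phi_+$ is uniformly Lipschitz in $x$. The slope $s_n$ tends to $-c$, so for large $n$,
\[
\im\dot\theta=\eta\Big(s_n+\frac1{4|\lambda|^2}\Big)\ge0\quad\text{on }\overline D.
\]
Along the segment, solve the unperturbed equation
\[
\dot\omega=(W+i\dot\theta)\omega,\qquad\omega(t_0)=e_2.
\]
Then $\omega$ is analytic in $\lambda\ne0$, and $|\omega|=1$ for real $\lambda$. For $\lambda\in\C_+$, put $d_\pm=\det(\phi_\pm,\omega)$. By (\ref{ray}),
\begin{equation}\label{dpm}
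d(d_+)=\det(dR_+,\omega),\qquad d(d_-)=2i\dot\theta\,d_-\,dt+\det(dR_-,\omega).
\end{equation}
Since $\im\dot\theta\ge0$, it follows that $|d_\pm(t)|\le C+C\int_{t_0}^t|\omega|\,dm$.

We also have $a\omega=d_+\phi_--d_-\phi_+$. On the two arcs, Gronwall's inequality therefore gives
\[
|\omega(t)|\le B:=1+\frac C\delta\exp\Big(\frac C\delta\,m([0,\infty))\Big),\qquad t_0\le t\le t_n.
\]
The constant $B$ is independent of $t_0$, $x_0$, and $n$. By the maximum principle, $|\omega(t)|\le B^{h(\lambda)}$ in $D$, where $h$ is the harmonic measure of the arcs.

Now use the first equation of (\ref{dpm}) at $\lambda_*$. At time $t_n$ it gives
\[
|\phi_+|\,B^{h(\lambda_*)}\ge|d_+(t_n)|\ge1-\varepsilon-CB\,m([t_0,\infty)).
\]
Let $n\to\infty$, then $\varepsilon\to0$ and $t_0\to\infty$. Since $h(\lambda)\le C\eta$ for $|\lambda|\in J\cap(0,\rho)$, the first inequality follows.

For the second inequality, take the half-annulus in $\{|\lambda|>\rho\}$, where $\im\dot\theta\le0$ for large $n$. Take $x_0$ near $-\infty$, and solve $\dot\omega=(W-i\dot\theta)\omega$ with $\omega(t_0)=e_1$. The roles of $\phi_+$ and $\phi_-$ are then interchanged.
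\end{proof}

\begin{theorem}\label{profiles}
Let $t_n\to\infty$, and let $u(x_n+\cdot,t_n+\cdot)$ converge to a limit solution $q$. Then $q(\cdot,0)$ is either zero or a pulse state. In the second case, $-x_n/t_n$ converges to its speed. In both cases, $u(x_n+\cdot,t_n)\to q(\cdot,0)$ locally uniformly.
\end{theorem}

\begin{proof}
{\em Identification of the limit.} Pass to a subsequence such that $-x_n/t_n\to c$ and Lemma \ref{lem-limit} applies. For each fixed $x$, use Lemma \ref{lem-key} with $x_n+x$ in place of $x_n$. For $|\lambda|\in J$ and $|\lambda|<\rho$, it gives $|\gamma_+\phi_+[q](x)|\ge e^{-C_J\eta}$. Letting $x\to-\infty$, we obtain $|a[q]|\ge e^{-(C_J+K)\eta}$. For $|\lambda|>\rho$, use $\phi_-$ and let $x\to+\infty$. Thus $A=A[q]$ satisfies
\[
e^{-(C_J+2K)\eta}\le|A(\lambda)|\le1,\qquad|\lambda|\in J.
\]
It follows that $A$ is inner, that its zeros lie on $|\lambda|=\rho$, and that its singular measure is carried by $\{0,\pm\rho,\infty\}$. Lemma \ref{lem-jost}(c) excludes point masses at $0$ and $\infty$, as well as zeros on the imaginary axis. Together with the symmetry of $A$, this gives (\ref{state}) if $0<\rho<\infty$, and $A\equiv1$ otherwise. By Lemma \ref{lem-state}, $q(\cdot,0)$ is continuous, and it is zero or a pulse state of speed $c$. In the second case $c$ does not depend on the subsequence.

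{\em Uniform convergence.} We must exclude thin spikes. We combine an interaction functional of the kind used in \cite{GP} with De Giorgi's iteration, as applied to conservation laws in \cite{Si}. Write $u_n,v_n$ for the translates. Fix $x_0$ and $\varepsilon>0$, put $c_0=\frac12\|u\|_{L^\infty}^2$, and let
\[
\Gamma=\{-\tau\le t\le0,\ |x-x_0|\le\tau+c_0|t|\},\qquad g_n(t)=\sup_{|x-x_0|\le1}|v_n(x,t)|.
\]
By (\ref{mass}) and $v_x=u$, we have $\int_{-\tau}^0g_ndt\le\varepsilon$ for all $n$ if $\tau$ is small. For a level $k_0\ge-\|u\|_{L^\infty}$, put
\[
k(t)=k_0+\int_{-\tau}^tg_n\,ds,\qquad z=(u_n-k)_+\mathbf 1_\Gamma,\qquad F_j=\frac j2\int_0^z\zeta^{j-1}(k+\zeta)^2d\zeta.
\]
The entropy inequalities, the bound $v_n\le k'$ on $\Gamma$, and $0\le F_j\le c_0z^j$ imply
\begin{equation}\label{sub}
(z^j)_t-(F_j)_x=-\nu_j\le0,\qquad j=1,2,3.
\end{equation}
Fix $t_1\in[-\tau,0)$ and let $Z=\int z(x,t_1)dx$. Then $\int z\,dx\le Z$ for $t\ge t_1$, and each $\nu_j$ has mass at most $CZ$ on $(t_1,0)$.

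Put $H=\frac14\int_0^z(k+\zeta)^4d\zeta$. Since $F_1=\frac12k^2z+\frac12kz^2+\frac16z^3$, equations (\ref{sub}) show that $(F_1)_t-H_x$ is a measure of total variation at most $CZ$ on $(t_1,0)$. Differentiating $\iint_{x<x'}z(x)F_1(x')\,dx\,dx'$ in time gives $\int_{t_1}^0\!\int(zH-F_1^2)\,dx\,dt\le CZ^2$. On the other hand,
\[
zH-F_1^2=\frac18\int_0^z\!\!\int_0^z(\zeta-\zeta')^2(2k+\zeta+\zeta')^2d\zeta\,d\zeta'\ge\frac{z^6}C.
\]
Therefore
\begin{equation}\label{sixth}
\int_{t_1}^0\!\int z^6\,dx\,dt\le CZ^2.
\end{equation}

The monotonicity of $\int z\,dx$ is a local maximum principle. Apply it to the reversed solution $q(-x,-t)$ and use the continuity of $q(\cdot,0)$. This shows that $q\le q(x_0,0)+\varepsilon$ on $\Gamma$ if $\tau$ is small. Fix such a $\tau$. Let $z_i$ correspond to the level $k_0=q(x_0,0)+(2-2^{-i})\varepsilon$, and let $Z_i=\int z_i(x,-2^{-i}\tau)dx$. Then $Z_0\to0$ as $n\to\infty$.

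Since $z_{i+1}\le(2^{i+1}/\varepsilon)^5z_i^6$, monotonicity and (\ref{sixth}) give $Z_{i+1}\le C_{\varepsilon,\tau}64^iZ_i^2$. For large $n$, it follows that $Z_i\to0$ as $i\to\infty$. Hence $u_n(x,0)\le q(x_0,0)+3\varepsilon$ for $|x-x_0|<\tau$. The same argument for $-u$ completes the proof.
\end{proof}

\section{Soliton resolution for the short-pulse equation (\ref{sp})}

The convergence of $a(\lambda,t)$ was established in (\ref{a-conv}). We now assemble the local limits and count their eigenvalues.

\medskip
\begin{proof}[Proof of Theorem \ref{main}(i)]
We pass to subsequences freely. Suppose that $q_1,\dots,q_k$ have been found, where $k\ge0$, and put
\[
f_n^k=u(\cdot,t_n)-\sum_{j\le k}q_j(\cdot-x_n^j),\qquad\delta_k=\lim_{n\to\infty}\|f_n^k\|_{L^\infty}.
\]
If $\delta_k=0$, stop. Otherwise, using left-continuous representatives, choose $x_n^{k+1}$ with $|f_n^k(x_n^{k+1})|\ge\delta_k/2$. The functions $f_n^k$ tend to zero uniformly within any bounded distance of $x_n^1,\dots,x_n^k$. Hence $|x_n^{k+1}-x_n^j|\to\infty$ for $j\le k$. By Remark \ref{rem-limit} and Theorem \ref{profiles}, $u(x_n^{k+1}+\cdot,t_n)$ converges locally uniformly to a pulse state $q_{k+1}$. Moreover, $|q_{k+1}(0)|\ge\delta_k/2$ and $x_n^{k+1}/t_n\to-c_{k+1}$.

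Lower semicontinuity gives $\sum_k\ell(q_k)\le\ell(u_0)$, so $\sum_k\|q_k\|_{L^\infty}\le\frac12\ell(u_0)$ by (\ref{trace}). Thus $\delta_k\to0$, and a diagonal subsequence satisfies (\ref{resolution}).

It remains to identify the eigenvalues. Fix a closed disc $D\subset\C_+$. By (\ref{ab}), the ratio $r=\beta/\alpha$ satisfies
\begin{align*}
r'&=-2i\lambda r+\lambda(1+r^2)\sin2\lambda u+2i\lambda(1-\cos2\lambda u)r,\\
(\log\alpha)'&=i\lambda(\cos2\lambda u-1)-\lambda r\sin2\lambda u.
\end{align*}
For $\lambda\in D$ and $|r|\le1$, the first equation gives $-(|r|^2)'\le-2\eta|r|^2+Cu^2$. So there is $\varepsilon=\varepsilon(D)>0$ with the following property. If $|u|\le\varepsilon$ on an interval $I$ and $|r|\le1$ at its right end $x_I$, then $|r|\le1$ on $I$ and
\begin{equation}\label{gap}
\int_I|(\log\alpha)'|\,dx\le C_D\Big(\int_Iu^2dx+|r(x_I)|^2\Big).
\end{equation}

Take any $k_0$ with $\delta_{k_0}<\varepsilon/2$. For large $R$ and then large $n$, we have $|u(\cdot,t_n)|\le\varepsilon$ outside the windows $|x-x_n^k|\le R$, $k\le k_0$. Let $\lambda\in D$ with $a_\infty(\lambda)\ne0$. At each window, Lemma \ref{lem-limit} gives $a_\infty=\gamma_+\gamma_-a[q_k]$, so $\gamma_+(\lambda)$ and $a[q_k](\lambda)$ are nonzero. Letting $n\to\infty$ and then $R\to\infty$, we get
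\[
\frac{\alpha(x_n^k-R,t_n)}{\alpha(x_n^k+R,t_n)}\to a[q_k](\lambda),\qquad r(x_n^k-R,t_n)\to0.
\]
Recall that $r(+\infty)=0$, $\alpha(+\infty)=1$, and $\alpha(-\infty)=a$. Applying (\ref{gap}) on the intervals complementary to the windows, we obtain
\[
\Big|\log|a_\infty(\lambda)|-\sum_{k\le k_0}\log|a[q_k](\lambda)|\Big|\le C_DM(u_0).
\]
Hence $a_\infty$ and $\prod_{k\le k_0}a[q_k]$ have the same zeros inside $D$, with the same multiplicities. This holds for every $D$ and all sufficiently large $k_0$, which proves the claim.
\end{proof}

\section{Absence of pulses of infinite order at most times}

We first show that a state with $\kappa>0$ cannot return to its initial shape. Poincar\'e recurrence will then show that such states are rarely seen.

\begin{lemma}\label{lem-return}
Let $q$ be a limit solution such that $q(\cdot,0)$ is a pulse state with $\kappa>0$. There is no sequence $(x_n,t_n)$ with $t_n\to\infty$ and $q(x_n+\cdot,t_n)\to q(\cdot,0)$ in $L^1_\loc$.
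\end{lemma}

\begin{proof}
We begin with an inequality. Let $f\not\equiv0$ be analytic with $|f|\le1$ in $\C_+$, and let $D_r=\{\lambda\in\C_+:|\lambda-\rho|<r\}$. Then
\begin{equation}\label{area}
\frac1r\iint_{D_r}\log\frac1{|f|}\,d\xi\,d\eta\le CR\log\frac1{|f(\rho+iR)|},\qquad0<r\le R.
\end{equation}
Indeed, by the canonical factorization, $\log(1/|f|)$ is a positive superposition of $\eta$, of the kernels
\[
k(\lambda,z)=\frac1{4\im z}\log\Big(1+\frac{4\eta\im z}{|\lambda-z|^2}\Big),\qquad z\in\C_+,
\]
and of their limits for $z\in\R$. These kernels satisfy
\[
\frac{\eta}{|\lambda-\bar z|^2}\le k(\lambda,z)\le C\min\Big(\frac1{|\lambda-z|},\frac{\eta}{|\lambda-z|^2}\Big).
\]
For one kernel, the left side of (\ref{area}) is at most $Cr^2/(r^2+|z-\rho|^2)$, and $Rk(\rho+iR,z)\ge\frac12R^2/(R^2+|z-\rho|^2)$. The inequality for $\eta$ is immediate.

Suppose now that such a sequence exists. Since $q$ has no dissipation, its function $a$ is independent of time. Lemma \ref{lem-limit} then gives $\gamma_+\gamma_-=1$, and so $|\gamma_\pm|\ge e^{-K\eta}$.

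Write $\phi_\pm^n$, $\theta_n$ for the values at $(x_n,t_n)$, and $\phi_\pm^0$ for the values at $(0,0)$. Let $Y_n$ be the propagator of $\Phi_x=U\Phi$, $\Phi_t=V\Phi$ from $(0,0)$ to $(x_n,t_n)$, along two horizontal segments and a vertical one on which Lemma \ref{lem-lax} holds. It is analytic for $\lambda\ne0$, has determinant one, and is unitary for real $\lambda$. Hence $\|Y_n(\bar\lambda)\|=\|Y_n(\lambda)\|\ge1$. By Lemma \ref{lem-lax} with $m=0$, we have $Y_n\phi_\pm^0=e^{\pm i\theta_n}\phi_\pm^n$. Thus $aY_n$ is a sum of two matrices of rank one, and
\begin{equation}\label{two}
\Big||\phi_+^n||\phi_-^0|e^{-\im\theta_n}-|\phi_-^n||\phi_+^0|e^{\im\theta_n}\Big|\le|a|\,\|Y_n\|\le2e^{2K\eta+|\im\theta_n|}.
\end{equation}

Define $r_n>0$ by $r_n^2|\partial_\lambda\theta_n(\rho)|+r_n^3t_n=1$, so that $r_n\to0$, and substitute $\lambda=\rho+r_n\zeta$. Along a subsequence,
\[
r_n\big(\theta_n(\lambda)-\theta_n(\rho)\big)\to p(\zeta)=p_1\zeta+p_2\zeta^2
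\]
locally uniformly, where $p_1,p_2$ are real and not both zero.

We claim that $r_n\log|\phi_+^n|\to0$ in $L^1$ on the half-disc $\{|\zeta|<2,\ \im\zeta>0\}$. Its positive part is $O(r_n^2)$. For fixed $x>0$, Lemma \ref{lem-jost}(b) gives $|\phi_+^n|\ge e^{-(2x+K)\eta}|\alpha(x_n+x,t_n)|$. Apply (\ref{area}) to $f=e^{iK\lambda}\alpha(x_n+x,t_n,\lambda)$. The upper limit of the $L^1$ norm of the negative part is then at most
\[
CR\Big(2KR+\log\frac1{|\alpha(x,0,\rho+iR)|}\Big).
\]
Letting $x\to+\infty$ and then $R\to0$ proves the claim. The same argument applies to $\phi_-^n$ and $\phi_\pm^0$. After passing to a subsequence, all four convergences hold almost everywhere.

Since $\im p\ne0$ almost everywhere, one of the two terms on the left of (\ref{two}) dominates the other. By (\ref{state}), $|a|\le\exp(K\eta-\kappa\eta/|\lambda-\rho|^2)$. Hence
\[
\liminf_{n\to\infty}r_n\log\|Y_n\|\ge\frac{\kappa\im\zeta}{|\zeta|^2}\quad\text{almost everywhere in the half-disc}.
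\]
On the other hand, $r_n\log\|Y_n\|$ is nonnegative, subharmonic in $|\zeta|<2$, and symmetric under conjugation. It is bounded in $L^1$ there, by the upper bound in (\ref{two}) and by (\ref{area}) with $f=A$, $R=1$. So it is uniformly bounded on $|\zeta|<1$. This contradicts the lower bound near $\zeta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
By Lemma \ref{lem-limit}, $a_\infty=\gamma_+\gamma_-a[q_k]$ with $|\gamma_\pm|\le e^{K\eta}$. If $q_k$ has $\kappa>0$, the singular inner factor of $a_\infty$ therefore has a point mass. This proves the last assertion.

In the general case, extend $u$ by $u_0$ for $t<0$ and write $\tau_{x,t}u=u(x+\cdot,t+\cdot)$. Let $\mathcal K$ be the closure of $\{\tau_{x,t}u:x\in\R,\ t\ge0\}$ in $C(\R,L^1_\loc)$. It is compact and metrizable. The function
\[
P(q)=\int e^{-|x|}q(x,0)^2dx
\]
is continuous on $\mathcal K$, and $\mathcal K^*=\{P>0\}$ is locally compact. Let $\Omega\subset\mathcal K^*$ be the set of nonzero limit solutions. It is closed in $\mathcal K^*$ and invariant under all translations. Let $\mathcal G\subset\Omega$ consist of those $q$ for which $q(\cdot,0)$ is a multi-pulse.

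{\em Step 1: $\mathcal G$ is closed in $\mathcal K^*$.} Let $q_j\in\mathcal G$ converge to $q\in\Omega$. Each $A[q_j]$ is a subproduct of the Blaschke product of $a_\infty$. Along a subsequence, these converge to another subproduct $B$, and $\ell(q_j)$ converges. By Lemma \ref{lem-limit}, $A[q]$ divides $e^{2iK\lambda}B$ in the algebra of bounded analytic functions. Hence $q$ has $\kappa=0$.

{\em Step 2: invariant measures.} Define
\[
\nu_T(E)=\frac1T\big|\{(x,t)\in\R\times[0,T]:\tau_{x,t}u\in E\}\big|,\qquad E\subset\mathcal K^*.
\]
Then $\int P\,d\nu_T\le2M(u_0)$. Let $\nu$ be any vague limit of $\nu_T$ on $\mathcal K^*$ as $T\to\infty$. It is carried by $\Omega$, and $\int P\,d\nu\le2M(u_0)$.

If $g\in C_c(\mathcal K^*)$ and $t\ge0$, then $g\circ\tau_{x,t}\in C_c(\mathcal K^*)$, because a solution that vanishes at time zero vanishes afterwards. The integrals of $g$ and $g\circ\tau_{x,t}$ against $\nu_T$ differ by $O(t/T)$. So $\nu$ is invariant under all translations of $\Omega$.

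{\em Step 3: recurrence.} For an open set $O\subset\mathcal K^*$ with $\inf_OP>0$ and an integer $j\geq1$, let
\[
E=\{q\in O\cap\Omega:\ \tau_{x,t}q\notin O\ \text{for all }x\in\R,\ t\ge j\}.
\]
For any $q\in\Omega$, the set $\{(x,t):\tau_{x,t}q\in E\}$ lies in a time strip of width $j$. Its horizontal sections have length at most $2M(u_0)/\inf_OP$. So its area is bounded independently of $q$.

On $\Omega$, the quantity $M(q)=\frac12\int P(\tau_{x,0}q)\,dx$ is invariant under translations. Invariance of $\nu$ and Fubini's theorem give, for every $T$,
\[
2T\int_EM\,d\nu=\int P(q)\,\big|\{(x,t)\in\R\times[0,T]:\tau_{x,t}q\in E\}\big|\,d\nu(q).
\]
The right side is bounded in $T$, so $\nu(E)=0$. Let $O$ run through a countable base and $j$ through the positive integers. We conclude that $\nu$-almost every $q$ is a limit of $\tau_{x_n,t_n}q$ with $t_n\to\infty$. By Lemma \ref{lem-return}, $\nu$ is carried by $\mathcal G$.

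{\em Step 4: the set $\mathcal T$.} By Step 3, $\nu_T(\mathcal C)\to0$ for every compact $\mathcal C\subset\mathcal K^*\setminus\mathcal G$. Apply this to the compact set $\bigcup_{|x|\le1}\tau_{x,0}\mathcal C$, which is also disjoint from $\mathcal G$. It follows that the set of times $t$ for which $\tau_{x,t}u\in\mathcal C$ for some $x$ has density zero.

By Step 1, $\mathcal K^*\setminus\mathcal G$ is covered by the interiors of an increasing sequence of such compact sets. A diagonal choice gives one set of density zero that contains each of the corresponding sets of times up to a bounded set. Let $\mathcal T$ be its complement. Every nonzero limit of $\tau_{x_n,t_n}u$ with $t_n\in\mathcal T$, $t_n\to\infty$, then lies in $\mathcal G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The sum in (\ref{resolution}) is continuous, which proves the statement about jumps.

Suppose that the moduli are distinct, and let $t_n\in\mathcal T$. Each $q_k$ is a nonzero multi-pulse, so it has exactly one eigenvalue $\lambda_j$, and every $\lambda_j\in\Lambda$ occurs once. For the corresponding limit solution, Lemma \ref{lem-lax} with $m=0$ shows that the norming constant evolves as $b_j(t)=b_j(0)e^{-it/(2\lambda_j)}$. By Lemma \ref{lem-state}, this solution is a translate of the pulse (\ref{pulse}) for all $t\in\R$. It is a graph at all times, so $4\arg\lambda_j=\max_{y,t}|w|\le\pi/2$.

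Finally, consider
\[
\inf_{x_j,\psi_j}\Big\{\Big\|u(\cdot,t)-\sum_jQ_{\lambda_j,\psi_j}(\cdot-x_j)\Big\|_{L^\infty}+\sum_j2^{-j}\min\Big(1,\Big|\frac{x_j}t+\frac1{4|\lambda_j|^2}\Big|\Big)\Big\}.
\]
By Theorem \ref{main}, every sequence $t_n\to\infty$ in $\mathcal T$ has a subsequence along which this quantity tends to zero. Hence it tends to zero as $t\to\infty$ in $\mathcal T$. Choose $x_j(t)$ and $\psi_j(t)$ attaining the infimum to within $1/t$.
\end{proof}

\begin{remark}
{\rm The constant $\pi/8$ in Corollary \ref{cor} cannot be lowered, since every pulse with $\arg\lambda<\pi/8$ is itself a smooth global solution.}
\end{remark}

\end{document}
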